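\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{sub}[equation]{}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\sU}{\mathsf{U}}
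\newcommand{\sD}{\mathsf{D}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\crs}{\mathrm{cr}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\rb}{\overline{\rho}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\eu}{eu}

\title[The Breuil--M\'ezard conjecture for tame types]{Traces on prismatic crystals and the Breuil--M\'ezard conjecture for tame types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Breuil--M\'ezard conjecture for every tame inertial type and every regular Hodge type, in its potentially crystalline and its potentially semistable form. The result holds for unramified groups with connected centre and simply connected derived group, over any finite extension of $\QQ_p$, whenever $p$ is good. In particular it settles a conjecture of Feng and Le Hung at good primes. The proof is local. We realise special fibres of deformation rings as traces of Hecke correspondences on smooth moduli of log prismatic crystals, and compute these traces in the extended affine Weyl group.
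\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Overview}
Fix a finite extension $K/\QQ_p$ with residue field $k$, a reductive group $G$ over $\OO_K$, and a mod $p$ $L$-parameter $\rb$ for $G$. The potentially crystalline ($*=\crs$) or potentially semistable ($*=\st$) lifts of $\rb$ with regular Hodge type $\lambda+\eta$ and inertial type $\tau$ are classified by a quotient $R_{\rb}^{\lambda+\eta,\tau,*}$ of the framed deformation ring. According to the Breuil--M\'ezard conjecture there should be cycles $\mathcal{C}_\sigma$, independent of $\lambda$, $\tau$ and $*$, with
\begin{equation}\label{BM}
[\Spec R_{\rb}^{\lambda+\eta,\tau,*}/\varpi]=\sum_\sigma m^*(\sigma,\lambda,\tau)\,\mathcal{C}_\sigma .
\end{equation}
Here
\begin{itemize}
\item the sum is over the irreducible $\overline{\FF}_p$-representations $\sigma$ of $G(k)$;
\item $m^*(\sigma,\lambda,\tau)$ is the multiplicity of $\sigma$ in the reduction of $V(\lambda)\otimes\sigma^*(\tau)$, where $V(\lambda)$ is algebraic of highest weight $\lambda$ and $\sigma^*(\tau)$ is given by the inertial Langlands correspondence.
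\end{itemize}
For $\GL_n$ the conjecture is formulated in \cite{BM02,EG23}. For other groups one uses Deligne--Lusztig theory to define $\sigma^*(\tau)$ when $\tau$ is tame. Feng and Le Hung \cite[Conjecture 1.2.2]{FLH} conjecture the potentially crystalline identities, for all $\lambda$ and all tame $\tau$, for unramified groups over $\QQ_p$. The main cases established so far are these.
\begin{enumerate}
\item The group $\GL_2$ over $\QQ_p$, through the $p$-adic Langlands correspondence \cite{Kis09,Pas15,HT15,Tun21}.
\item The groups $\GL_2$ \cite{GK14} and $\GL_3$ \cite{BLHL} with $\lambda=0$, through automorphy lifting.
\item Unramified $K$ and tame $\tau$ which is generic relative to $\lambda$. See \cite{LLHLM} for $\GL_n$ and \cite{FLH} for general $G$.
\item Trivial $\tau$ and small $\lambda$, with $K$ allowed to ramify. Bartlett proved this for $\GL_2$ \cite{Bar21} and obtained one inequality for split groups \cite{Bar25}. Pham and Yin \cite{PY} recently proved the equality for split groups, for weights up to roughly $(p+e-1)/e$, where $e$ is the ramification index.
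\end{enumerate}
Outside (1) the weights are always bounded in terms of $p$. In this paper we remove the bound on the weights, the genericity of the tame type, and the restriction on ramification.

\subsection*{Main result}
Suppose that $G$ has connected centre and simply connected derived group, as in \cite{GHS,FLH}. A tame inertial type determines a geometric conjugacy class in the sense of Deligne--Lusztig. We take $\sigma^{\crs}(\tau)$ to be the semisimple character of $G(k)$ in that class, and $\sigma^{\st}(\tau)$ the regular one; see \ref{types}. For trivial $\tau$ these are the trivial and the Steinberg representation.

\begin{theorem}\label{A}
Let $K/\QQ_p$ be finite and let $G$ be a reductive group over $\OO_K$ with connected centre and simply connected derived group. Assume $p$ is good for $G$. Then for every $\rb$ there are unique integral cycles $\mathcal{C}_\sigma$ such that \eqref{BM} holds for every dominant $\lambda$, every tame inertial type $\tau$, and both $*=\crs$ and $*=\st$.
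\end{theorem}

Every prime is good for $\GL_n$, every odd prime is good for a classical group, and every $p\geq7$ is good for all $G$.

Each $\mathcal{C}_\sigma$ is an integral combination of crystalline special fibres, with coefficients independent of $\rb$. Identities between cycles can be tested on versal rings, so the theorem gives the same identities on the Emerton--Gee stack, as in \cite[\S8.3]{EG23}. Up to the usual choices of duals, it therefore proves \cite[Conjecture 1.2.2]{FLH} for good $p$, and the tame part of \cite[Conjecture 8.2.2]{EG23} for all $p$, $n$ and $K$.

Three things are not proved here. We say nothing about wildly ramified types. We do not show that the $\mathcal{C}_\sigma$ are effective. We also exclude bad primes. The last restriction enters only through the following estimate, in which $N$ is the number of positive roots of $G$.

\begin{theorem}\label{B}
Under the hypotheses of Theorem~\ref{A}, the number of $L$-parameters with coefficients in a finite field $\FF_q$ of characteristic $p$ is $O(q^{\dim\hG+[K:\QQ_p]N})$.
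\end{theorem}

This is the expected upper bound for the dimension of the reduced Emerton--Gee stack. It is due to Emerton and Gee for $\GL_n$ \cite{EG23}, and Lin has treated further groups, including classical ones \cite{Lin}. Our argument is uniform in the root system.

\subsection*{Method}
The argument has three parts.

\subsubsection*{Part 1: Local models with a varying connection}
The local models of \cite{Bar21,Bar25,PY} are degenerations $M_\mu$ of products of flag varieties. They lie in the locus of lattices preserved by one fixed differential operator. In large weights this locus is too big, and it no longer describes Galois representations. We let the operator vary, and we replace it by the descent datum of a log prismatic crystal. Such descent data are unobstructed. As a result the space of triples, consisting of a descent datum and two lattices adapted to it, is paved by affine spaces with no bound on the relative position of the lattices. A cycle class on it is therefore determined by equivariant localisation. The scheme $M_\mu$ spreads out over all descent data, and the resulting class localises to a product of Weyl numerators.

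Localisation was introduced into this subject by Feng and Le Hung \cite{FLH}, along with actions of the affine Weyl group, and was applied to $M_\mu$ by Pham and Yin \cite{PY}. Our spaces of triples are nonlinear analogues of those in \cite{Vas,BFN}.

\subsubsection*{Part 2: From correspondences to deformation rings}
A class on the space of triples is a correspondence between smooth stacks of crystals. Compose it with Frobenius and intersect with the diagonal. The fixed points are Breuil--Kisin modules with descent data, so Kisin's construction \cite{Kis08} transports the intersection class to the deformation ring. The intersection may have excess dimension, but by Theorem~\ref{B} its image does not. We thus obtain an actual cycle, which we call the trace. The classes from Part 1 have as their traces the left hand sides of \eqref{BM}.

\subsubsection*{Part 3: Cyclicity}
The trace is unchanged by cyclically permuting a product of correspondences. Applied to the correspondences of Springer theory, this makes it invariant under Frobenius-twisted conjugation by the extended affine Weyl group. The rest is algebra. Invariance forces the trace to factor through the Grothendieck group of mod $p$ representations of $G(k)$. The value on an element of the affine Weyl group is then given by Jantzen's formula \cite{Jan81} for the reduction of a Deligne--Lusztig character.

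\section{Notation}

\begin{sub}
Write $d=[K:\QQ_p]=ef$, where $e$ is the ramification index. Choose a uniformiser $\pi$ with Eisenstein polynomial $E\in W(k)[u]$. Our coefficients lie in the ring of integers $\OO$ of a finite extension of $\QQ_p$, with uniformiser $\varpi$ and residue field $\FF$. We take $\OO$ large enough to receive all embeddings of $\OO_K$ and of $W(k')$, for a finite extension $k'/k$ splitting $G$, and to realise the finitely many tame inertial types.

Embeddings $K\to\OO[1/p]$ are denoted $\kappa$ and embeddings $k\to\FF$ are denoted $\kappa_0$. For each $\kappa_0$ choose one $\widetilde\kappa_0$ above it. In $(W(k)\otimes\OO)[u]=\prod_{\kappa_0}\OO[u]$ we have $E=\prod_\kappa E_\kappa$, where $E_\kappa$ has entry $u-\kappa(\pi)$ at $\kappa|_k$ and $1$ elsewhere.
\end{sub}

\begin{sub}
Throughout, the derived group of $G$ is simply connected and the centre of $G$ is a torus. Let $\hG$ be the pinned dual group over $\OO$ and ${}^LG=\hG\rtimes\operatorname{Gal}(k'/k)$. An $L$-parameter over $A$ is a continuous homomorphism $G_K\to{}^LG(A)$ over $\operatorname{Gal}(k'/k)$. Put $\delta=\dim\hG+dN$.

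Twisting $\hG$ by the $\operatorname{Gal}(k'/k)$-torsor $W(k')\otimes\OO$ gives a pinned group over $W(k)\otimes\OO$. Its components $H_{\kappa_0}$ are isomorphic to $\hG$, and we put $H=\prod H_{\kappa_0}$. For a $W(k)\otimes\OO$-algebra $B=\prod B_{\kappa_0}$ we write $H(B)=\prod H_{\kappa_0}(B_{\kappa_0})$. The Frobenius of $W(k')$ induces a pinned automorphism $\theta$ of $H$. It is built into the action on $H(B)$ of any Frobenius $\varphi$ of $B$.

Let $T\subset H$ be the maximal torus, $W$ the Weyl group and $X=X_*(T)=\bigoplus X_{\kappa_0}$. Then $X$ is the character lattice of $\operatorname{Res}_{k/\FF_p}G_k$, and the Frobenius of this group acts on it as $F=p\theta$. The group $\tW=X\rtimes W$ acts on $X\otimes\mathbb{R}$ by $(\ee^\nu w)x=\nu+wx$. Put $\sgn(\ee^\nu w)=\det w$, and define $F$ on $\tW$ by $F(v)Fx=F(vx)$. Our hypotheses on $G$ imply that each root $\alpha:X\to\ZZ$ of $H$ is surjective, and that each stabiliser $W_x\subset\tW$ is generated by affine reflections.

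Set $\fa=X\otimes\ZZ_{(p)}$, and call $x\in\fa$ \emph{generic} if it lies in an alcove. For $x\in\fa$ we have $\alpha(x)\in\ZZ$ if and only if $p\alpha(x)\in\ZZ$. Hence $W_{Fx}=F(W_x)$. Fix an alcove $C_0$ with $0$ in its closure.
\end{sub}

\begin{sub}
A Hodge type is a tuple $\mu=(\mu_\kappa)$ of dominant $\mu_\kappa\in X_{\kappa|_k}$. All our functors are covariant, and the cyclotomic character has Hodge type $1$. Fix $\eta_\kappa\in X_{\kappa|_k}$ pairing to $1$ with each simple root of $H_{\kappa|_k}$. For a Hodge type $\lambda$ let $V(\lambda)$ be the tensor product over $\kappa$ of the irreducible representations of $G\otimes_\kappa\OO[1/p]$ with highest weight $\lambda_\kappa$. Write $A(\mu_\kappa)=\sum\sgn(w)\ee^{w\mu_\kappa}$, the sum being over the Weyl group of $H_{\kappa|_k}$. The reduction of $V(\lambda)$ has character
$$h_\lambda=\prod_\kappa A(\lambda_\kappa+\eta_\kappa)/A(\eta_\kappa)\in\ZZ[X]^W.$$
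\end{sub}

\begin{sub}\label{types}
For $x\in\fa$ put $\Sigma_x=\{v\in\tW: vx=Fx\}$, and suppose this set is non-empty. Choose $m$ prime to $p$ with $mx\in X$. Let $\tau_x$ be the composite of the fundamental character $\gamma\mapsto\gamma(\pi^{1/m})/\pi^{1/m}$ of $I_K$ with the cocharacter $mx_{\kappa_0}$. Here an extension of $\kappa_0$ to $\overline{k}$ is used to transport roots of unity and to identify $H_{\kappa_0}$ with $\hG$. The conjugacy class of $\tau_x$ depends only on $\tW x$, and every tame inertial type arises in this way \cite[\S9]{GHS}.

For $v=\ee^\nu w$ let $R(v)$ be the Deligne--Lusztig character of $G(k)$ attached to the torus $T_w$, whose group of rational points has character group $X/(F-w)X$, and to the character $\nu$. Take $x'$ generic and close to $x$, and let $v_0\in\Sigma_x$ be the element for which $v_0x'$ and $Fx'$ lie in the same alcove. It indexes the maximally split torus of the geometric conjugacy class. By \cite[Theorem 10.7]{DL76} the class functions
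$$\sigma^{\crs}(\tau_x)=\frac{\sgn(v_0)}{|W_x|}\sum_{v\in\Sigma_x}R(v),\qquad \sigma^{\st}(\tau_x)=\frac1{|W_x|}\sum_{v\in\Sigma_x}\sgn(v)R(v)$$
are irreducible characters.
\end{sub}

\begin{sub}\label{rings}
Fix an $L$-parameter $\rb$ over $\FF$, with framed deformation ring $R$. There is an $\OO$-flat quotient $R^{\mu,\tau,*}$ whose points in finite $\OO[1/p]$-algebras are the potentially crystalline, respectively potentially semistable, lifts of type $(\mu,\tau)$. It is reduced, and for regular $\mu$ it is zero or equidimensional of dimension $1+\delta$. See \cite{Kis08} and \cite[\S3]{BG19}.
\end{sub}

\section{Cycles}

We use Chow groups with rational coefficients of finite type quotient stacks over $\FF$. Refined Gysin maps, homotopy invariance, localisation to torus fixed points and Riemann--Roch are all available for these \cite{Ful,EdG,Kre}.

\begin{lemma}\label{spec}
Let $j:S\to S'$ be a representable morphism of smooth connected quotient stacks over $\FF$. Let $M\to S'$ be an equidimensional quotient stack and put $r=\dim M+\dim S-\dim S'$. Let $\cY$ be a derived $p$-adic formal stack over $\OO$ whose derived special fibre is $M\times^{\mathbb{L}}_{S'}S$. Suppose that $\pi_i\OO_{\cY}$ is killed by a power of $p$ for $i>0$, and that the maximal $\OO$-flat closed substack $\cY^{\mathrm{fl}}$ has special fibre of dimension $\leq r$. Then $j^![M]=[\cY^{\mathrm{fl}}\otimes\FF]$ in $\CH_r(M\times_{S'}S)$.
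\end{lemma}
\begin{proof}
The sheaves $\pi_i\OO_\cY$ are coherent and almost all zero, because this holds modulo $\varpi$. A coherent sheaf $\mathcal{F}$ killed by a power of $p$ satisfies $[\mathcal{F}/\varpi]=[\mathcal{F}[\varpi]]$ in the Grothendieck group of the special fibre. In that group we therefore have
$$j^![\OO_M]=\sum_i(-1)^i[\pi_i\OO_\cY\otimes^{\mathbb{L}}\FF]=[\OO_{\cY^{\mathrm{fl}}}/\varpi].$$
Apply the Riemann--Roch transformation and take the terms of dimension $r$.
\end{proof}

\begin{sub}
A \emph{tower} is a limit $\bS=\varprojlim\bS^{(n)}$ of smooth connected quotient stacks whose transition maps are composites of affine bundles and of gerbes banded by vector groups. A \emph{correspondence} from $\bS$ to a tower $\bS'$ is the base change $C\to\bS$ of a projective morphism $C^{(n)}\to\bS^{(n)}$, together with a morphism $C\to\bS'$. It has \emph{rate} $s$ if the maps $C\to\bS'^{(n')}$ factor compatibly through $C^{(n)}$ whenever $sn-n'$ is sufficiently large.

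Put $\CH_r(C)=\CH_{r+\dim\bS^{(n)}}(C^{(n)})$, which does not depend on $n$. We write $a:\bS\to\bS'$ for a class in this group and call $r$ its \emph{degree}. A morphism of towers gives a class of degree $0$. Classes are composed in the usual way, by refined Gysin pullback along the diagonal of the middle stack at a large level. Degrees add and rates multiply. \emph{We write $ab$ for $a$ followed by $b$.}
\end{sub}

\begin{lemma}\label{cyclic}
Let $C$ be a correspondence of rate $p$ from $\bS$ to itself. For $n\gg0$ the stack
$$\Fix(C)=C^{(n)}\times_{\bS^{(n)}\times\bS^{(n)}}\bS^{(n)}$$
is independent of $n$, and so equals $C\times_{\bS\times\bS}\bS$. The same holds for the derived fibre product. For $a\in\CH_r(C)$ the pullback $\fix(a)\in\CH_r(\Fix(C))$ along the diagonal is also independent of $n$. If $a:\bS\to\bS'$ and $b:\bS'\to\bS$ have rates $1$ and $p$, then $\fix(ab)=\fix(ba)$.
\end{lemma}
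\begin{proof}
Let $a$ and $b$ be supported on $C_1$ and $C_2$. Choose large levels $n,n'$ for which both $C_1^{(n)}\to\bS'^{(n')}$ and $C_2^{(n')}\to\bS^{(n)}$ are defined. At these levels both fixed stacks are the pullback of $C_1^{(n)}\times C_2^{(n')}$ along the product of the two diagonals. Since Gysin maps commute, both classes are the pullback of $a\times b$. For the independence of $n$, apply the same reasoning to the transition map $\bS^{(n+1)}\to\bS^{(n)}$ and to $C^{(n)}$, viewed as a correspondence from $\bS^{(n)}$ to $\bS^{(n+1)}$.
\end{proof}

The independence of $n$ is a form of the truncation argument of Pappas and Rapoport \cite[\S2]{PR09}.

\section{Crystals}

\begin{sub}\label{prism}
Let $\fS=W(k)[[u]]$ with $\varphi(u)=u^p$. Let $\fS^\bullet$ be the \v{C}ech nerve of the Breuil--Kisin log prism in the absolute log prismatic site of $\OO_K$. We view $\fS^1$ as an $\fS$-algebra through one face map and call the other $\iota$. We use the following facts from \cite[\S\S2, 5]{DL23} and \cite{GMW}.
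\begin{itemize}
\item $\fS^1$ is $(p,u)$-completely flat over $\fS$, and the $\fS^i$ are its completed tensor powers.
\item As a complete $\delta$-algebra over $\fS$ it is generated by an element $z$ with $\iota(u)=u(1+Ez)$. Its elements have Taylor expansions in $K[[u-\pi,z]]$.
\item $\fS^1/E$ is the $p$-completed divided power algebra over $\OO_K$ on $z$.
\end{itemize}
Both $\iota(u)/u$ and $\iota(E)/E$ are $\equiv1$ modulo $(p,u)$. Hence $\fS^\bullet/(p,u)$ is the cochain algebra of the divided power additive group $\mathbb{G}_a^\sharp$ over $k$. A representation of this group is a module with a locally nilpotent endomorphism. Consequently
\begin{equation}\label{cd1}
Z^1(\fS^\bullet/(p,u))=kz,\qquad H^i(\fS^\bullet/(p,u))=0\quad(i\geq2).
\end{equation}
For $m$ prime to $p$ we adjoin $t=u^{1/m}$, with $\iota(t)=t(1+Ez)^{1/m}$ and $\varphi(t)=t^p$. Then $\fS^\bullet[t]$ is the analogue of $\fS^\bullet$ for $K(\pi^{1/m})$.
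\end{sub}

\begin{lemma}\label{frob}
Let $J$ be the kernel of the degeneracy $\fS^1\to\fS$. Then $\varphi(J)\subset E\fS^1$, and modulo $E$ the element $\varphi(z)/E$ is a multiple of $z$ by a unit of $\OO_K$.
\end{lemma}
\begin{proof}
For $j\geq1$ we have $\varphi^j(E)\varphi^j(z)=(1+Ez)^{p^j}-1$, and modulo $E$ the element $\varphi^j(E)$ is $p$ times a unit. As $\fS^1/E$ has no $p$-torsion, $\varphi^j(z)\equiv0$ modulo $E$. Dividing the identity with $j=1$ by $E$ gives the second assertion. The ideal $J$ is topologically generated by $z$ and its iterates under the $\delta$-structure. Their images under $\varphi$ are polynomials over $\ZZ[1/p]$, without constant term, in the $\varphi^j(z)$ with $j\geq 1$. So they vanish modulo $E$ too.
\end{proof}

\begin{sub}\label{spaces}
For an $\OO$-algebra $A$ in which $p$ is nilpotent, let $\fS^i_A$ be the $u$-adic completion of $\fS^i\otimes_{\ZZ_p}A$, and put $LH(A)=H(\fS_A[1/u])$. A \emph{cocycle} is an element $c\in H(\fS^1_A[1/u])$ with $c_{02}=c_{01}c_{12}$, that is, a descent datum on the trivial torsor. A change of frame acts by $c\cdot g=g^{-1}c\,\iota(g)$.

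Let $x\in\fa$ and choose $m$ with $mx\in X$, so that $u^x=t^{mx}$ makes sense. Put $\fn=(t)$ if $*=\crs$ and $\fn=(1)$ if $*=\st$. Define
\begin{align*}
P_x&=\{g\in LH: u^{-x}gu^x\in H(\fS_A[t])\},\\
\cA^*_x&=\{c: c\cdot u^x\in H(\fS^1_A[t]),\ c\cdot u^x\equiv1\bmod\fn\},\\
\cB^*_x&=\{c: c\cdot u^x\in H(\fS^1_A[t]),\ c\cdot u^x\equiv1\bmod\fn E\}.
\end{align*}
These do not depend on $m$. In the frame $u^x$ they consist of elements invariant under $\mu_m$, which acts on $t$ by scaling and on $H$ through $mx$. The group $P_x$ preserves $\cA_x^*$ and $\cB_x^*$, and we denote the quotient stacks by $\bA^*_x$ and $\bB^*_x$. \emph{We omit the superscript when $*=\crs$.}

By Lemma~\ref{frob}, Frobenius gives morphisms
$$\varphi:\bA^*_x\to\bB^*_{Fx}.$$
For $v=\ee^\nu w\in\tW$, changing the frame by $\dot v=u^\nu\dot w$ gives isomorphisms
$$v:\bA^*_{vx}\to\bA^*_x,\qquad v:\bB^*_{vx}\to\bB^*_x.$$
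A superscript $(n)$ denotes the analogous object defined modulo $\fn E^n$ in the frame $u^x$.

Over $\FF$ we have $E=u^e$, and $P_x$ is a parahoric group, with connected reductive quotient $\overline{P}_x$. Let $H_{x,r}$, respectively $H_{x,r+}$, consist of those $g$ with $u^{-x}gu^x\equiv1$ modulo $u^r$, respectively modulo a larger power of $u$. Then $\cA_x$ is the space of cocycles in $H_{x,0+}$, and $\cB_y$ is the space of cocycles in $H_{y,e+}(1+Ez)^{-y}$. If $y\in F\fa=p\fa$, the last factor is $\equiv1$ modulo $u^{pe}$ and may be dropped. Thus over $\FF$ the stack $\bA_x$ depends only on the facet of $x$, and $\bB_{Fx}$ depends only on the facet of $Fx$.
\end{sub}

\begin{lemma}\label{affine}
\begin{enumerate}
\item Over $\FF$, the spaces $\cA_x^{(n)}$ and $\cB_x^{*,(n)}$ and their transition maps are iterated $P_x$-equivariant affine bundles. In particular $\bA_x$ and $\bB^*_x$ are towers.
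\item Over $\FF$ and for $n\gg0$, the space $\cB_y\cap\cA_x$ is the preimage of a closed subscheme of $\cB_y^{(n)}$ which is an iterated $T$-equivariant affine bundle over a point.
\item Over $\OO$, each $\cB_x^{*,(n+1)}\to\cB_x^{*,(n)}$ is a torsor under a vector group. Hence $\cB_x^{*,(n)}$ is a formal affine space.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a central extension of cosimplicial groups with kernel $\fm^\bullet$. The obstruction to lifting a cocycle lies in $H^2(\fm^\bullet)$, and the lifts form a torsor under $Z^1(\fm^\bullet)$.

For (1), work in the frame $u^x$ and filter by powers of $t$. This gives central extensions whose kernels are sums of direct factors of $\fS^\bullet_A/u$. Now apply \eqref{cd1}. For (2), note that $H_{y,e+}\cap H_{x,0+}$ is the product of its intersections with $T$ and with the root groups. In the frame $u^y$ the same filtration applies to it.

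For (3), the kernel at level $n\geq1$ is $\fm_n^\bullet\otimes_\OO A$, where $\fm_n^\bullet$ is the module of $\mu_m$-invariants in $\Lie H\otimes\fn E^n\fS^\bullet[t]/\fn E^{n+1}$. This is a complex of flat complete $\OO$-modules. By d\'evissage from \eqref{cd1}, its reduction has no cohomology in degrees $\geq2$, and has $Z^1$ of dimension $\operatorname{rank}\fm_n^0$. Lifting a splitting, the complex $\fm_n^1\to\fm_n^2\to\cdots$ is the sum of a contractible complex and a free module $Z^1(\fm_n^\bullet)$ of this rank. The assertion follows.
\end{proof}

\begin{sub}\label{residue}
Work over $\FF$. Let $x\in\fa$, and let $x'\in\fa$ be generic and close to $x$. The image of $P_{x'}$ in $\overline{P}_x$ is a Borel subgroup. Let $\fu$ be the Lie algebra of its unipotent radical, and define $\fu'$ likewise for $Fx$ and $Fx'$.

For $c\in\cA_x^{\st}$, the reduction of $c\cdot u^x$ modulo $t$ is a homomorphism $\mathbb{G}_a^\sharp\to\overline{P}_x$. Call its derivative $\res(c)$. In any representation the homomorphism is $\sum_i\res(c)^iz^i/i!$. So it is determined by $\res(c)$, and $\res(c)$ is nilpotent. The space $\cA_{x'}$ consists of those $c$ for which the homomorphism lands in the unipotent radical. By the proof of Lemma~\ref{affine}, such homomorphisms correspond bijectively to elements of $\fu$, and $\res:\cA_{x'}\to\fu$ is smooth with zero fibre $\cA_x$. In particular a field-valued point of $\cA^{\st}_x$ lies in $\cA_{x'}$ as soon as its residue lies in the Borel subalgebra.

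For $c\in\cB^{\st}_{Fx}$ define $\res'(c)\in\Lie\overline{P}_{Fx}$ by $(c\cdot u^{Fx}-1)/E\equiv\res'(c)z$ modulo $t$. The map $\res'$ is smooth, the preimage of $\fu'$ is $\cB_{Fx'}$, and the preimage of $0$ is $\cB_{Fx}$.
\end{sub}

\begin{lemma}\label{transverse}
On $\cA_{x'}$ one has $\res'\circ\varphi=\psi\circ\res$ for an isomorphism $\psi:\fu\to\fu'$ fixing $0$.
\end{lemma}
\begin{proof}
The map $\varphi/E$ sends $tJ$ into $t\fS^1[t]$, so a morphism $\psi$ with this property exists. It is $T$-equivariant through $\theta$. By Lemma~\ref{frob} its derivative at $0$ is invertible. The weights of $\fu$ lie in an open half-space, so $\psi$ is an isomorphism.
\end{proof}

\section{Local models}

\begin{sub}
The quotient $\Fl_x=LH/P_x$ is the $p$-adic completion of an ind-projective $\OO$-scheme, which we also denote $\Fl_x$. Its special fibre is a partial affine flag variety. Its generic fibre is the product over $\kappa$ of the affine grassmannians of $H_{\kappa|_k}$ at $u=\kappa(\pi)$ \cite{PZ,Lev16}. We call its points \emph{lattices}.

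Until Proposition~\ref{flags} we work over $\FF$. Let $[\mathcal{S}/P_y]$ and $[\mathcal{S}'/P_x]$ be two of the towers of Lemma~\ref{affine}. For a $P_y$-stable projective subscheme $\Omega\subset\Fl_x$ put
$$\mathcal{T}=\{(c,gP_x)\in\mathcal{S}\times\Omega: c\cdot g\in\mathcal{S}'\}.$$
Then $[\mathcal{T}/P_y]$ is a correspondence of rate $1$. A class on it, taken up to enlarging $\Omega$, is a \emph{Hecke class}. A composite of Hecke classes is regarded as a Hecke class by pushing forward along the map which forgets the middle lattice.

Push a Hecke class $a$ forward to $\mathcal{S}\times\Fl_x$ and apply homotopy invariance. This gives
$$\loc(a)\in\CH^{P_y}(\Fl_x)\subset\CH^T(\Fl_x).$$
Equivalently, $\loc(a)$ is the Gysin restriction of $a$ to the fibre over any $T$-fixed point of $\mathcal{S}$. By the projection formula $\loc$ turns composition into convolution.

Let $\mathbb{K}$ be the fraction field of $\operatorname{Sym}X^*(T)_\QQ$, and form the twisted group ring $\mathcal{R}=\mathbb{K}\rtimes\tW$. When $x$ is generic, localisation embeds $\CH^T(\Fl_x)$ in $\mathcal{R}$, sending the fixed point $\dot vP_x$ to $v$. Between generic points convolution becomes multiplication in $\mathcal{R}$.
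\end{sub}

\begin{proposition}\label{injective}
If $x$ and $y$ are generic then $\loc$ is injective on Hecke classes $\bB_y\to\bA_x$.
\end{proposition}
\begin{proof}
The group $P_y$ is an extension of $T$ by a pro-unipotent group, so we may use $T$-equivariant Chow groups. Let $\Omega$ be the union of $r$ Schubert cells. The cell through $\dot vP_x$ is parametrised by a product of affine root groups in $P_y$. Over this cell $\mathcal{T}$ is therefore, $T$-equivariantly, the product of the cell with $\cB_y\cap\cA_{vx}$. By Lemma~\ref{affine}(2), $\CH^T(\mathcal{T})$ is generated over $\operatorname{Sym}X^*(T)_\QQ$ by $r$ elements.

A $T$-fixed point of $\cB_y$ is a $T$-valued cocycle $\equiv1$ modulo $u$, and so lies in every $\cA_{vx}$. Thus $\mathcal{T}$ contains all the $T$-fixed points of $\cB_y\times\Omega$. By the localisation theorem $\loc\otimes\mathbb{K}$ is an isomorphism onto a space of dimension $r$. A module of rank $r$ with $r$ generators is free, so $\loc$ is injective.
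\end{proof}

\begin{sub}\label{springer}
Let $x,x'$ be as in \ref{residue} and put $n_x=\dim\fu$. The stack $[\cA_x/P_{x'}]$ is a flag bundle over $\bA_x$ and a closed substack of $\bA_{x'}$. Its fundamental class gives Hecke classes
$$\sU:\bA_x\to\bA_{x'},\qquad\sD:\bA_{x'}\to\bA_x$$
of degrees $n_x$ and $-n_x$. In the same way $[\cB_{Fx}/P_{Fx'}]$ gives $\sU':\bB_{Fx}\to\bB_{Fx'}$ and $\sD':\bB_{Fx'}\to\bB_{Fx}$.

Write $\varepsilon_x=\sum_{w\in W_x}\sgn(w)w$, and let $\eu(\fu)$ be the product of the weights of $\fu$. Then $\loc(\sD)$ is $\eu(\fu)$ times the base point, while
\begin{equation}\label{locU}
\loc(\sU)=[P_x/P_{x'}]=(-1)^{n_x}\eu(\fu)^{-1}\varepsilon_x.
\end{equation}
The same formulae hold for $\sD'$ and $\sU'$.
\end{sub}

\begin{lemma}\label{UD}
We have $\sU\varphi=\varphi\sU'$, $\sD\varphi=\varphi\sD'$ and $\sU\sD=(-1)^{n_x}|W_x|$.
\end{lemma}
\begin{proof}
Frobenius induces the isomorphism $\theta:\overline{P}_x\to\overline{P}_{Fx}$, and so identifies the two flag bundles. This gives the first identity. By Lemma~\ref{transverse} the map $\varphi:\cA_{x'}\to\cB_{Fx'}$ is transverse to $\cB_{Fx}$, with preimage $\cA_x$. This gives the second. Finally, the normal bundle $\fu$ of $[\cA_x/P_{x'}]$ in $\bA_{x'}$ has the Chern roots of the relative cotangent bundle over $\bA_x$. Its top Chern class has degree $(-1)^{n_x}|W_x|$ on the fibres, and the self-intersection formula gives the third.
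\end{proof}

We now spread out the degenerations of \cite{Bar21}. Let $\mu$ be a Hodge type with each $\mu_\kappa$ either regular or zero. Write $\Delta_\kappa$ for the product of the positive roots of $H_{\kappa|_k}$, and put
$$m_\mu=\prod_{\mu_\kappa\neq0}A(\mu_\kappa)/\Delta_\kappa.$$
This is a central element of $\mathcal{R}$.

\begin{proposition}\label{flags}
Let $x\in\fa$. For $n\gg0$ there is an $\OO$-flat and $P_x$-stable closed formal subscheme $M=M^*_{x,\mu}$ of $\cB^{*,(n)}_x\times\Fl_x$, projective over $\cB_x^{*,(n)}$, with the following properties.
\begin{enumerate}
\item Its generic fibre is smooth over that of $\cB^{*,(n)}_x$, of relative dimension $N\cdot\#\{\kappa:\mu_\kappa\neq0\}$. A point $(c,gP_x)$ over the ring of integers of a finite extension of $\OO[1/p]$ lies in $M$ if and only if $g$ has relative position $\mu_\kappa$ at each $\kappa(\pi)$ and $c\cdot g\in\cA_x^{\st}$.
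\item On $M$ the cocycle $c\cdot gu^x$ is integral and $\equiv1$ modulo $\fn\prod_{\mu_\kappa=0}E_\kappa$. In particular $c\cdot g\in\cA^*_x$.
\item The class $\loc[M\otimes\FF]$ is $m_\mu$ times the base point of $\Fl_x$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $B$ be the ring of functions on $\cB_x^{*,(n)}$ and let $c$ be the universal cocycle. In the notation of the proof of Lemma~\ref{affine}, the coboundary $\fm_j^0\to Z^1(\fm_j^\bullet)$ is multiplication by $(1+\pi E'(\pi)z)^j-1$. For $j\geq1$ this is an injection between free modules of equal rank, so it is bijective after inverting $p$. Successive approximation gives a unique $\mu_m$-invariant
$$h\in H(\fS_B[t][1/p]/E^n),\qquad h\equiv1\bmod E,\qquad c\cdot u^xh=1.$$

Extend scalars so that $t$ lies in the completed local ring at each $u=\kappa(\pi)$, and use the frame $u^xh$ there. In this frame a lattice $g'$ is preserved by $c$ exactly when $g'^{-1}\iota(g')$ has no pole along $E$. That is the case for $g'=g_\kappa E_\kappa^{\nu}$ with $g_\kappa$ constant. Conversely, the coefficient of $z$ in $g'^{-1}\iota(g')$ is $uE\,g'^{-1}dg'/du$. Over a field of characteristic zero a preserved lattice is therefore fixed by rotation about $\kappa(\pi)$, and so has this form. Thus the preserved lattices in position $\mu$ form a family of products of flag varieties over $B[1/p]$. Let $M$ be the $p$-adic completion of the closure of this family in $\Spec B\times\Fl_x$. This proves (1), and $P_x$-stability follows from (1) and flatness.

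For (2), work over an affine chart of $M$, with ring $B'$, on which the lattice has a representative $g$ and $c$ lifts to all levels. Use a faithful representation of $H$. The map $\iota$ is congruent to the structure map modulo $t$, so the entries of $c\cdot gu^x-1$ lie in $\fn E^{-r}\fS^1_{B'}[t]$ for some $r$. The quotient of this module by $\fn\prod_{\mu_\kappa=0}E_\kappa\cdot\fS^1_{B'}[t]$ has no $p$-torsion. So (2) may be checked after inverting $p$, where it follows from the previous paragraph.

For (3), restrict to the $T$-fixed section $c\cdot u^x=1$. The flat part of the fibre is the closure $M_\mu\subset\Fl_x$ of a product of flag varieties. By (1) the higher homotopy sheaves of the derived fibre are $p$-power torsion. Lemma~\ref{spec}, applied to the quotients by $T$, gives $\loc[M\otimes\FF]=[M_\mu\otimes\FF]$. The fixed points in the generic fibre of $M_\mu$ are the lattices $\prod E_\kappa^{w_\kappa\mu_\kappa}$. Their tangent Euler classes are $\prod_{\mu_\kappa\neq0}\sgn(w_\kappa)\Delta_\kappa$, and they specialise to $u^{\sum w_\kappa\mu_\kappa}$. Specialising the localisation formula, as in \cite{FLH,PY}, gives (3).
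\end{proof}

\section{Dimension bounds}

In this section we prove Theorem~\ref{B}. It is independent of the preceding three sections, and the letters $\lambda$ and $\nu$ now denote rational cocharacters of $\hG$.

\begin{sub}
Put $\fg=\Lie\hG$ over $\overline{\FF}_p$. The prime $p$ is good, and the quotients of the character and cocharacter lattices by the root and coroot lattices are torsion free. So, up to separable isogeny and torus factors, $\hG$ satisfies the standard hypotheses of \cite[\S2.9]{Jan04}; see \cite{Her}. Hence stabilisers of elements of $\fg$ and of $\fg^*$ are smooth, and there are finitely many nilpotent orbits.

Fix a rational inner product on cocharacters which is invariant under the Weyl group and under $\operatorname{Gal}(k'/k)$. Given $\lambda$ and an interval $I$, write $\fg I$ for the sum of the $\lambda$-weight spaces with weight in $I$. Let $Q_\lambda$ be the parabolic subgroup with Lie algebra $\fg[0,\infty)$. Let $U_\lambda$ be its normal subgroup generated by the root groups in $\fg[1,\infty)$.
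\end{sub}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $\rho$ be an $L$-parameter over $\FF_q$ and let $\Pi\subset G_K$ be wild inertia. The $p$-group $\rho(\Pi)$ lies in some $U_\lambda$. By Kempf's theorem \cite{Kem} there is a shortest such $\lambda$, and $Q_\lambda$ and $U_\lambda$ are then uniquely determined. (If $\rho(\Pi)=1$ then $\lambda=0$.) These groups are therefore defined over $\FF_q$ and normalised by $\rho(G_K)$. After conjugating by $\hG(\FF_q)$, the cocharacter $\lambda$ is dominant and Galois invariant. It is the shortest vector pairing to at least $1$ with all roots of $U_\lambda$, so it belongs to a finite set independent of $q$.

Fix such a $\lambda$, and write $Q$ and $U$ for the two groups. Since $\hG/Q$ has $O(q^{\dim\hG/Q})$ points, it suffices to show that there are $O(q^{\dim Q+dN})$ parameters $\rho$ with values in ${}^LQ(\FF_q)$ for which $\lambda$ is shortest. Put
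$$n_1=\dim U,\qquad n_0=\dim\fg(0,1),\qquad V=\fg[1,\infty)/\fg[2,\infty).$$
The reduction $\rho_0$ of $\rho$ modulo $U$ is tame and acts on $V$. Let $h(\rho_0)=\dim H^0(G_K,V^*(1))$.

\begin{claim}
$\dim H^2(G_K,\Lie U)=h(\rho_0)$.
\end{claim}

By local duality we must show that a $\Pi$-invariant functional on $\Lie U$ kills $\fg[2,\infty)$. Suppose one does not. Let $j\geq2$ be the largest weight on which it is non-zero, and let $\xi\in\fg^*$ be its component there. Thus $\xi$ has $\lambda$-weight $-j$. For $\gamma\in\Pi$ let $n_\gamma\in\fg$ be the weight one component of $\rho(\gamma)$. Invariance, evaluated on vectors of weight $j-1\geq1$, shows that every $n_\gamma$ annihilates $\xi$.

Let $\nu$ be a shortest rational cocharacter for which $\xi$ has all its weights $\geq1$. Since $\lambda$ scales $\xi$, it lies in $Q_\nu$, and we may assume that it commutes with $\nu$. The stabiliser of $\xi$ is smooth and contained in $Q_\nu$, so $n_\gamma\in\Lie Q_\nu$. Hence $\rho(\Pi)\subset U_{\lambda+\epsilon\nu}$ for small $\epsilon>0$, and the minimality of $\lambda$ gives $(\lambda,\nu)\geq0$. On the other hand $\xi$ has weights $\geq1+\epsilon j$ for $\nu-\epsilon\lambda$. The minimality of $\nu$ gives $|\nu-\epsilon\lambda|\geq(1+\epsilon j)|\nu|$ for all $\epsilon>0$, so $(\lambda,\nu)<0$. This contradiction proves the claim.

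\smallskip
Next we count the lifts of a given $\rho_0$. Choose finitely many topological generators of $G_K$, and lift their images under $\rho_0$ to ${}^LQ(\FF_q)$. The group $U$ is nilpotent of finite exponent, so the lifts of $\rho_0$ over all $\FF_q$-algebras factor through one finite quotient of $G_K$. They therefore form a closed subscheme of a fixed power of $U$, cut out by words in the generators. Give the coordinate on a root group its $\lambda$-weight. Multiplication in $U$ is then homogeneous, and conjugation by ${}^LQ$ does not raise weighted degrees. So the equations have degree bounded independently of $\rho_0$ and $q$. By B\'ezout's inequality, the total degree of the irreducible components is bounded too.

The tangent space at $\rho$ is $Z^1(G_K,\Lie U)$. If $\lambda$ is shortest for $\rho$, the claim and the Euler characteristic formula show that it has dimension $(d+1)n_1+h(\rho_0)$. Such points lie only on components of at most this dimension, so there are $O(q^{(d+1)n_1+h(\rho_0)})$ of them. As $dn_1+n_0\leq dN$, it remains to prove
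\begin{equation}\label{tamesum}
\sum_{\rho_0}q^{h(\rho_0)}=O(q^{\dim Q/U+n_0}).
\end{equation}

The parameter $\rho_0$ is given by the images $s$ and $\phi$ of a generator of tame inertia and of a Frobenius element. The element $s$ is semisimple and $\phi s\phi^{-1}=s^{|k|}$. So $s$ lies in one of finitely many geometric conjugacy classes of $Q/U$, each of which meets the maximal torus. Let $V_s\subset V$ be the eigenspace on which $s$ acts by the cyclotomic character. It is stable under $\phi$, and $q^{h(\rho_0)}$ is the number of $\FF_q$-rational $b\in V_s$ on which $\phi$ also acts by the cyclotomic character. Thus \eqref{tamesum} counts the points of a fixed variety of triples $(s,\phi,b)$.

Fix $s$ in the maximal torus, and let $Z$ be its centraliser in $Q/U$, so that $\Lie Z=\fg^s[0,1)$. We must show that the pairs $(\phi,b)$ form a variety of dimension at most $\dim Z+n_0$. For given $b$, the possible $\phi$ form at most one coset of the stabiliser $Z_b$. Identify $V$ with $\fg[1,2)$, and stratify $V_s$ by its intersections with the finitely many nilpotent orbits. The orbit maps are separable, so a tangent vector at $b$ to its stratum has the form $[a,b]\in V_s$, and we may take $a\in\fg^s$. Only the components of $a$ with weights in $(-1,1)$ contribute to weights in $[1,2)$. Those with weights in $[0,1)$ give vectors tangent to the orbit $Zb\subset V$. The stratum therefore has dimension at most $\dim Zb+n_0$ at $b$. Adding $\dim Z_b$ gives the required bound.
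\end{proof}

\section{Breuil--Kisin modules and traces}

\begin{sub}\label{etale}
Representations of $G_K$ on finite $\ZZ/p^a$-modules are equivalent to \'etale $\varphi$-modules over $\fS[1/u]/p^a$ with descent data along $\fS^\bullet$. This is the logarithmic form \cite[\S7.5]{KY} of \cite[\S3]{BS23}. Indeed, \'etale $\varphi$-modules are insensitive to perfection, and the generic fibre of the perfection of $\fS^\bullet$ is the \v{C}ech nerve of $K(\pi^{1/p^\infty})$ over $K$.

Apply this to the representations of ${}^LG$. Let $A$ be an Artin local $\OO$-algebra with finite residue field. Then $H$-torsors over $\fS_A[1/u]$ are trivial, because $H$ is split with simply connected derived group. So the groupoid of $L$-parameters over $A$, modulo $\hG(A)$, is equivalent to the groupoid of pairs
\begin{equation}\label{pairs}
(c,g),\qquad c\text{ a cocycle},\quad g\in LH(A),\quad \varphi(c)\cdot g=c,
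\end{equation}
modulo the action $(c,g)\cdot h=(c\cdot h,\varphi(h)^{-1}gh)$ of $LH(A)$.
\end{sub}

\begin{sub}\label{kisin}
Let $C$ be a correspondence from one of our towers to itself, composed of Hecke correspondences and a single Frobenius. We allow a Hecke correspondence to land in $\bA_x^{\st}$ if it is followed at once by $\varphi$. Then $C$ has rate $p$. A point of $Y=\Fix(C)$ is locally a pair \eqref{pairs} together with finitely many lattices. These lattices have bounded height with respect to Frobenius, and they satisfy integrality conditions with respect to $c$. The latter are closed conditions, as $\fS^1$ is topologically free over $\fS$.

Lattices of bounded height in a given family of \'etale $\varphi$-modules form a projective scheme \cite{Kis08,PR09,Lev15}. Apply this over the Artinian quotients of $R/\varpi$ and use formal GAGA, as in \cite[\S1]{Kis08}. We obtain a projective $R/\varpi$-scheme $\cL$ whose completion along the closed fibre maps to $Y$. By \ref{etale}, this map induces on deformation groupoids a torsor under the formal group of $\hG$. By Grothendieck's existence theorem and Tannaka duality \cite{HR} it comes from a morphism
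$$\cL\to Y.$$
This morphism is flat and raises dimensions of cycles by $\dim\hG$, as one checks on the completed local rings at closed points.
\end{sub}

\begin{lemma}\label{image}
The image of $\cL$ in $\Spec R/\varpi$ has dimension at most $\delta$.
\end{lemma}
\begin{proof}
Let $Y'\to Y$ be the projective morphism which classifies a second system of lattices, of the same kind, in the same pair \eqref{pairs}. Then $\cL\times_R\cL=\cL\times_YY'$. Let $Y_j\subset Y$ be the locus where the fibre of $Y'$ has dimension $j$. The fibres of the map from $Y_j(\FF_q)$ to the groupoid of $L$-parameters are sets of rational points of these fibres, so they have $O(q^j)$ elements. By Theorem~\ref{B} the groupoid $Y_j(\FF_q)$ has cardinality $O(q^{j+dN})$. By Lang--Weil, $\dim Y_j\leq j+dN$.

The preimage of $Y_j$ in $\cL$ thus has closure of dimension at most $j+\delta$. It is a union of $j$-dimensional fibres of $\cL\to\Spec R$. The dimension formula shows that every point of its image has dimension at most $\delta$.
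\end{proof}

\begin{sub}\label{trace}
Let $a\in\CH_{dN}(C)$. Pull $\fix(a)$ back to $\cL$ and push it forward to the image of $\cL$. By Lemma~\ref{image}, rational equivalence is trivial on $\delta$-dimensional cycles in that image. We obtain a cycle
$$\tr(a)\in Z_\delta(\Spec R/\varpi)\otimes\QQ.$$
Gysin maps and flat pullback commute with proper pushforward. So $\tr(a)$ is unchanged if we enlarge $\Omega$ or forget an intermediate lattice. Lemma~\ref{cyclic} gives
\begin{equation}\label{trcyc}
\tr(ab)=\tr(ba).
\end{equation}
\end{sub}

\section{Comparison with deformation rings}

\begin{sub}\label{hodge}
We recall three facts about a lattice in a $p$-adic representation of the Galois group of $K(\pi^{1/m})$.
\begin{enumerate}
\item It is semistable if and only if its \'etale $\varphi$-module contains a Breuil--Kisin module $\mathfrak{M}$ over $\fS[t]$ which is preserved by the descent datum \cite[\S5]{DL23}. A Breuil--Kisin module in a given \'etale $\varphi$-module is unique \cite{Kis06}.
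\item In that case $\mathfrak{M}/t\,[1/p]\cong D_{\st}$, and the relative position of $\varphi^*\mathfrak{M}$ and $\mathfrak{M}$ along $E$ is the Hodge type. The functor $\mathfrak{M}$ is a tensor functor which is exact away from the closed point of $\Spec\fS[t]$ \cite{Kis06,Lev15}.
\item It is crystalline if and only if, in addition, the descent datum is $\equiv1$ modulo $t$.
\end{enumerate}
We justify (3). In the crystalline case the descent datum comes from the non-logarithmic \v{C}ech nerve \cite{BS23}. The augmentation ideal of that nerve is the closed $\delta$-ideal generated by $(\iota(t)-t)/E$, and this maps into the $\delta$-ideal $(t)$. Conversely, a Galois element $\gamma$ acts through a map $\fS^1[t]\to A_{\inf}$ which sends $z$, and hence $J$, into the $\delta$-ideal generated by $\varphi^{-1}([\epsilon]-1)$. The congruence then gives $(\gamma-1)\mathfrak{M}\subset t\varphi^{-1}([\epsilon]-1)A_{\inf}\otimes\mathfrak{M}$. This implies crystallinity by \cite[\S7.1]{Gao}.
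\end{sub}

\begin{proposition}\label{compare}
Let $\mu$ be regular, let $x\in\fa$ and $v\in\Sigma_x$, and write $M=M^*_{x,\mu}$. The class
$$v\,[M\otimes\FF]\,\varphi:\ \bB^*_{Fx}\to\bB^*_x\to\bA^*_x\to\bB^*_{Fx}$$
has trace $[\Spec R^{\mu,\tau_x,*}/\varpi]$.
\end{proposition}
\begin{proof}
By Proposition~\ref{flags}(2) the correspondence is defined over $\OO$. Modulo any power of $\varpi$ the ideals $(E^n)$ and $(u^{en})$ agree up to a bounded shift in $n$, so the correspondence has rate $p$ there. The proof of Lemma~\ref{cyclic} shows that its derived fixed loci form a derived $p$-adic formal stack $\cY$. The construction of \ref{kisin}, applied over $R$, gives a projective $R$-scheme $\cL$. Its completion is formally smooth of relative dimension $\dim\hG$ over the classical stack underlying $\cY$.

\begin{claim}
$\cL[1/p]\to\Spec R[1/p]$ is an isomorphism onto $\Spec R^{\mu,\tau_x,*}[1/p]$.
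\end{claim}

A point of $\cL$ in a finite local $\OO[1/p]$-algebra comes from a point in a finite flat $\OO$-algebra. In the frame $u^x$ it gives a $\mu_m$-equivariant Breuil--Kisin torsor over $\fS[t]$, whose descent datum is integral and $\equiv1$ modulo $\fn$. By uniqueness of Breuil--Kisin modules the morphism is injective on such points. As it is proper, it is a closed immersion; compare \cite[1.6.4]{Kis08}. By \ref{hodge} the parameter becomes semistable, respectively crystalline, over $K(\pi^{1/m})$, and it has Hodge type $\mu$. Inertia acts on the frame $u^x$, and hence on $D_{\st}$, through $\tau_x$. So the closed immersion factors through $\Spec R^{\mu,\tau_x,*}[1/p]$.

The target is reduced, so it remains to lift each of its points over the ring of integers $\OO'$ of a finite extension. By \ref{hodge}(2) we get an $H$-torsor on the punctured spectrum of $\fS_{\OO'}[t]$. It extends over the closed points because $H$ is reductive and the base is regular of dimension two. By uniqueness it is stable under the inertia group of $K(\pi^{1/m})/K$ after an unramified extension; that is, it is $\mu_m$-equivariant. As $\mu_m$ is linearly reductive and $H$ is smooth, after enlarging $\OO'$ an equivariant torsor is determined by the conjugacy class of the action at $t=0$ on the generic fibre. This action is given by $\tau_x$, so the torsor comes from a $P_x$-torsor. Its cocycle lies in $\cA^*_x$ by \ref{hodge}(1) and (3), and its Frobenius has relative position $\mu$. By Proposition~\ref{flags}(1) it gives a point of $\cL$. This proves the claim.

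\smallskip
The claim holds for every $\rb$ over every finite extension of $\FF$. By \ref{rings}, the generic fibre of $\cY$ is therefore empty or of pure dimension $dN$. Fix a large level $n$ and consider $\cY\to[M/P_x^{(n)}]$. Modulo $\varpi$ this is a base change of the diagonal of the smooth stack $\bB_{Fx}^{*,(n)}$, so it is quasi-smooth. Quasi-smoothness is detected by the cotangent complex modulo $\varpi$. Hence $\cY$ is, smooth-locally, the derived zero locus of finitely many functions on a formal scheme smooth over $M$. By Proposition~\ref{flags}(1) the ambient generic fibre is regular, and the expected dimension of $\cY$ is $dN$. The functions therefore form a regular sequence after inverting $p$. Thus $\pi_i\OO_\cY$ is $p$-power torsion for $i>0$.

Lemma~\ref{spec} now shows that $\fix$ of our class is $[\cY^{\mathrm{fl}}\otimes\FF]$. Its pullback to $\cL$ is the divisor of $\varpi$ on $\cL^{\mathrm{fl}}$. By the claim $\cL^{\mathrm{fl}}\to\Spec R^{\mu,\tau_x,*}$ is proper and birational, so this divisor pushes forward to the divisor of $\varpi$.
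\end{proof}

\section{Twisted conjugation}

From now on everything is over $\FF$. For $x\in C_0\cap\fa$ let $\cI_x\subset\mathcal{R}$ be the image under $\loc$ of the Hecke classes $a:\bB_{Fx}\to\bA_x$ of degree $dN$. By Proposition~\ref{injective} there is a linear map
$$\Tr_x:\cI_x\to Z_\delta(\Spec R/\varpi)\otimes\QQ,\qquad\Tr_x(\loc a)=\tr(\varphi a).$$

\begin{lemma}\label{independent}
The pair $(\cI_x,\Tr_x)$ does not depend on $x\in C_0\cap\fa$.
\end{lemma}
\begin{proof}
By \ref{spaces} it depends only on the alcove containing $Fx$. The region $F(C_0)$ is convex, so it suffices to compare points $y_1=Fx_1$ and $y_2=Fx_2$ in adjacent alcoves. Say they are separated by the wall $\alpha=j$, with $\alpha(y_1)<j$. This wall meets the open set $F(C_0)$, which is an alcove for the hyperplanes $\beta\in p\ZZ$. Hence $j\not\equiv0$ modulo $p$.

Let $y_0$ be a general point of the common face. A cocycle in $H_{y_0,e}$ has a residue in $\Lie\overline{P}_{y_0}$, namely the coefficient of $z$ in its class modulo $H_{y_0,e+}$. The spaces $\cB_{y_1}$ and $\cB_{y_2}$ consist of the cocycles with residue in the root line of $\alpha$ and of $-\alpha$ respectively. Their intersection consists of the cocycles with residue zero.

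The group $P_{y_1}$ is the product of $P_{y_1}\cap P_{y_2}$ and the root group of elements $h=x_\alpha(bu^j)$. We have
$$h^{-1}\iota(h)=x_\alpha\bigl(bu^j((1+Ez)^j-1)\bigr),$$
so $h$ translates the residue of a point of $\cB_{y_1}$ by $jb$. As $j\neq0$ in $\FF$, the map
$$[(\cB_{y_1}\cap\cB_{y_2})/(P_{y_1}\cap P_{y_2})]\to\bB_{y_1}$$
is an isomorphism. By symmetry the same holds for $y_2$. This identifies the two groups of Hecke classes. The identification preserves $\loc$, which can be computed at the cocycle $1$. It preserves traces because $\varphi$ factors through the stack on the left.
\end{proof}

We drop the subscript $x$. Let $\mu^0$ be the Hodge type which is $0$ at each $\widetilde\kappa_0$ and $\eta_\kappa$ at every other $\kappa$. Write $\varepsilon=\varepsilon_0=\sum_{w\in W}\sgn(w)w$, let $\Delta$ be the product of the positive roots of $H$, and put
$$\zeta=m_{\mu^0}\Delta^{-1}.$$
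This element commutes with translations, and $w\zeta=\sgn(w)\zeta w$ for $w\in W$.

\begin{proposition}\label{twisted}
\begin{enumerate}
\item For $b\in\cI$ and $v\in\tW$, both $bv$ and $F(v)b$ lie in $\cI$, and
$$\Tr(bv)=\Tr(F(v)b).$$
\item $\cI$ contains $v\,\zeta\varepsilon\,v'$ for all $v,v'\in\tW$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1) it suffices to treat the reflections in the walls of $C_0$ and the elements stabilising $C_0$. Write $b=\loc(a)$.

Let $s$ be such a reflection. Roots are surjective on $X$, so the corresponding face of $C_0$ contains a point $x\in\fa$ with $W_x=\{1,s\}$. Take $x'\in C_0\cap\fa$ nearby. By \ref{springer} we have $\loc(\sD\sU)=s-1$ and $\loc(\sD'\sU')=F(s)-1$. So $bs$ and $F(s)b$ lie in $\cI$. By \eqref{trcyc} and Lemma~\ref{UD},
$$\tr(\varphi\,a\,\sD\sU)=\tr(\sD\sU\,\varphi\,a)=\tr(\varphi\,\sD'\sU'a),$$
which is the required identity.

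If $v$ stabilises $C_0$ and $x\in C_0\cap\fa$, then $\bA_{vx}=\bA_x$. The isomorphisms of \ref{spaces} satisfy $v\varphi=\varphi F(v)$ as maps $\bA_{vx}\to\bB_{Fx}$. Hence $\tr(\varphi av)=\tr(v\varphi a)=\tr(\varphi F(v)a)$. This says $\Tr_x(bv)=\Tr_{vx}(F(v)b)$, and Lemma~\ref{independent} finishes the proof of (1).

For (2), let $y\in C_0\cap\fa$. On the special fibre of $M^{\crs}_{y,\mu^0}$ we have $c\cdot gu^y\equiv1$ modulo $tu$, by Proposition~\ref{flags}(2). Since $|\alpha(y)|<1$ for every root, it follows that $c\cdot g\equiv1$ modulo $u$. Pushing forward along $\Fl_y\to\Fl_0$ therefore gives a Hecke class $\bB_y\to\bA_0$ of degree $(d-f)N$. Follow it by $\sU:\bA_0\to\bA_x$, where $x\in C_0\cap\fa$. The result has degree $dN$, and by \eqref{locU} and Proposition~\ref{flags}(3) it localises to $\pm\zeta\varepsilon$.

If $vC_0\subset F(C_0)$, choose $x\in C_0\cap\fa$ with $y=v^{-1}Fx\in C_0$. Precomposing with $v:\bB_{Fx}\to\bB_y$ shows that $v\zeta\varepsilon\in\cI$. The $F(\tW)$-translates of $F(C_0)$ contain every alcove, so every element of $\tW$ has the form $F(v_1)v$ with $v$ of this kind. Now (2) follows from (1).
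\end{proof}

\begin{proposition}\label{formula}
Let $\mu$ be regular. Let $x\in\fa$ lie in the closure of $C_0$, with $\Sigma_x\neq\emptyset$. Define $v_0$ as in \ref{types} using some $x'\in C_0$. Then
\begin{align*}
|W_x|\,[\Spec R^{\mu,\tau_x,\crs}/\varpi]&=\Tr\Bigl(m_\mu v_0\sum_{w\in W_x}\sgn(w)w\Bigr),\\
|W_x|\,[\Spec R^{\mu,\tau_x,\st}/\varpi]&=\Tr\Bigl(m_\mu v_0\sum_{w\in W_x}w\Bigr).
\end{align*}
\end{proposition}
\begin{proof}
Put $a=v_0[M^{\crs}_{x,\mu}\otimes\FF]$. By Lemma~\ref{UD} and \eqref{trcyc},
$$(-1)^{n_x}|W_x|\tr(a\varphi)=\tr(\varphi\,a\,\sU\sD)=\tr(\sD\varphi\,a\,\sU)=\tr(\varphi\,\sD'a\,\sU).$$
The choice of $v_0$ gives $\eu(\fu')v_0=v_0\eu(\fu)$ in $\mathcal{R}$. So $\loc(\sD'a\,\sU)=(-1)^{n_x}m_\mu v_0\varepsilon_x$, by \eqref{locU} and Proposition~\ref{flags}(3). Proposition~\ref{compare} now gives the first formula.

For the second, write $M=M^{\st}_{x,\mu}\otimes\FF$. Consider the flag bundle over $M$ pulled back from $\Fl_{x'}\to\Fl_x$. The residue of $c\cdot g$ defines a vertical vector field on it. Let $a'$ be the localised top Chern class of the relative tangent bundle, supported on the zeros of this vector field. By \ref{residue}, at each zero the cocycle lies in $\cA_{x'}$. Hence $a'$ is a Hecke class $\bB^{\st}_x\to\bA_{x'}$ of degree $dN$. Its pushforward to $M$ is $|W_x|[M]$, and $\loc(a')=m_\mu\sum_{w\in W_x}w$.

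Let $j:\bB_{Fx'}\to\bB^{\st}_{Fx}$ be the map induced by inclusion. The composite $\bA_{x'}\to\bA^{\st}_x\to\bB^{\st}_{Fx}$ is $\varphi j$. Therefore
$$|W_x|\tr(v_0[M]\varphi)=\tr(v_0a'\varphi j)=\tr(\varphi\,jv_0a').$$
Since $\loc(jv_0a')=m_\mu v_0\sum_{w\in W_x}w$, Proposition~\ref{compare} gives the second formula.
\end{proof}

\section{Main result}

\begin{sub}\label{algebra}
Let $\Gamma$ be the Grothendieck ring of $\overline{\FF}_p$-representations of $G(k)$. Restriction of algebraic representations gives a map $\ZZ[X]^W\to\Gamma$.

The ring $\QQ[\tW]$ acts faithfully on $\QQ[X]$. Put
$$A_0=\prod_{\kappa_0}A(\eta_{\widetilde\kappa_0}),\qquad\chi(g)=\varepsilon(g)/A_0\in\QQ[X]^W.$$
As the derived group of $G$ is simply connected, $\QQ[X]$ is free over $\QQ[X]^W$ and the pairing $\chi(gg')$ is perfect \cite[\S1]{KL87}. Choose dual bases $(f_i)$ and $(g_i)$. Then $\sum_if_i\chi(g_ig)=g$ for all $g$, which means that
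\begin{equation}\label{diagonal}
A_0=\sum_if_i\,\varepsilon\,g_i\quad\text{in }\QQ[\tW].
\end{equation}
The two facts about $\Gamma$ that we need are proved in Section~\ref{misc}.
\end{sub}

\begin{proof}[Proof of Theorem~\ref{A}]
For $g\in\QQ[X]$ put $\ell(g)=\Tr(\zeta g\varepsilon)$. This is defined by Proposition~\ref{twisted}(2). Part (1) of that proposition, applied to translations, gives
\begin{equation}\label{move}
\Tr(\zeta g\,\varepsilon\,g')=\ell(gF(g'))\qquad(g,g'\in\QQ[X]).
\end{equation}
Applied to $w\in W$ it gives $\sgn(w)\ell(g)=\ell(F(w)(g))$. Thus $\ell$ is anti-invariant under $W$, and so $\ell=\mathcal{Z}\circ\chi$ for a unique linear map
$$\mathcal{Z}:\QQ[X]^W\to Z_\delta(\Spec R/\varpi)\otimes\QQ.$$
Any $h\in\QQ[X]^W$ commutes with $\varepsilon$, so \eqref{move} gives $\ell(gh)=\ell(gF(h))$. Hence $\mathcal{Z}$ kills the ideal generated by the elements $F(h)-h$. By Lemma~\ref{steinberg} it factors through $\Gamma\otimes\QQ$.

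Now let $\mu=\lambda+\eta$, so that $m_\mu=\zeta h_\lambda A_0$. For $v=\ee^\nu w$, equations \eqref{diagonal} and \eqref{move} show that $m_\mu v\in\cI$ and
\begin{align*}
\Tr(m_\mu v)&=\sgn(w)\sum_i\Tr\bigl(\zeta\,h_\lambda\ee^\nu f_i\,\varepsilon\,w^{-1}(g_i)\bigr)\\
&=\sgn(w)\,\mathcal{Z}\Bigl(h_\lambda\sum_i\chi\bigl(f_i\,\ee^\nu F(w^{-1}(g_i))\bigr)\Bigr).
\end{align*}
By Lemma~\ref{jantzen} this says
$$\Tr(m_\mu v)=\sgn(v)\,\mathcal{Z}\bigl(\overline{V(\lambda)\otimes R(v)}\bigr).$$

Every tame type is $\tau_x$ for some $x$ in the closure of $C_0$, and $\Sigma_x=v_0W_x$. Substitute the last identity into Proposition~\ref{formula} and compare with the definitions in \ref{types}. For both values of $*$ we find
$$[\Spec R^{\lambda+\eta,\tau_x,*}/\varpi]=\mathcal{Z}\bigl(\overline{V(\lambda)\otimes\sigma^*(\tau_x)}\bigr).$$
So \eqref{BM} holds with $\mathcal{C}_\sigma=\mathcal{Z}(\sigma)$.

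Finally, $\sigma^{\crs}$ of the trivial type is the trivial representation, and the reductions of the $V(\lambda)$ span $\Gamma$ over $\ZZ$. Hence each $\mathcal{C}_\sigma$ is an integral combination of crystalline special fibres, with coefficients independent of $\rb$. This gives integrality and uniqueness.
\end{proof}

\section{Miscellany}\label{misc}

Both statements below are classical. The first is due to Steinberg, and the second is a form of Jantzen's formula \cite{Jan81}. We include proofs in our normalisation.

\begin{lemma}\label{steinberg}
The map $\ZZ[X]^W\to\Gamma$ is surjective, and its kernel is the ideal generated by the elements $F(h)-h$.
\end{lemma}
\begin{proof}
These elements lie in the kernel. Write a dominant weight as $\nu=\nu_0+F\nu_1$, with $\nu_0$ restricted and $\nu_1$ dominant. By Steinberg's tensor product theorem the simple module $L(\nu)$ is congruent to $L(\nu_0)\otimes L(\nu_1)$ modulo the ideal. If $\nu_1$ is not $W$-invariant, the weights of this tensor product have smaller height than $\nu$. By induction, the quotient ring is spanned by the $L(\nu)$ with $\nu$ restricted, taken modulo $(F-1)X^W$. These restrict bijectively to the simple modules of $G(k)$ \cite[\S9.2]{GHS}.
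\end{proof}

\begin{lemma}\label{jantzen}
For $v=\ee^\nu w$, the image of $\sum_i\chi\bigl(f_i\,\ee^\nu F(w^{-1}(g_i))\bigr)$ in $\Gamma\otimes\QQ$ is the reduction of $R(v)$.
\end{lemma}
\begin{proof}
The image is the trace of the $\Gamma\otimes\mathbb{C}$-linear endomorphism $g\mapsto\ee^\nu F(w^{-1}(g))$ of the free module $\mathbb{C}[X]\otimes_{\ZZ[X]^W}\Gamma$. Through Brauer characters, the points of $\Spec(\Gamma\otimes\mathbb{C})$ are the semisimple classes of $G(k)$. Centralisers of semisimple elements are connected, so such a class is determined by the corresponding $W$-orbit in $\Spec\mathbb{C}[X]$.

The fibre of our module at a class is the product, over the points $s$ of this orbit, of the coinvariant algebras of the stabilisers $W_s$. Only the points fixed by the isogeny $Fw^{-1}$ contribute to the trace. These are the elements of $T_w(\FF_p)$ in the given class. Such an $s$ contributes $\nu(s)$ times the trace of $Fw^{-1}$ on the coinvariant algebra of $W_s$.

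Let $G_s$ be the centraliser of $s$ in $\operatorname{Res}_{k/\FF_p}G_k$. Let $d_i$ be the degrees of the fundamental invariants of $W_s$, and $\epsilon_ip^{d_i}$ the eigenvalues of $Fw^{-1}$ on them. By the order formula for finite reductive groups, the trace on the coinvariant algebra is
$$\frac{\prod_i(1-\epsilon_ip^{d_i})}{\det(1-Fw^{-1})}=(-1)^{\operatorname{rk}G_s-\operatorname{rk}T_w}\,\frac{|G_s(\FF_p)|_{p'}}{|T_w(\FF_p)|},$$
where $\operatorname{rk}$ denotes the $\FF_p$-rank. Summing over $s$ gives the value of $R(v)$ on the class \cite[Proposition 7.5.3]{Car}.
\end{proof}

\begin{thebibliography}{LLHLM}
\bibitem[Bar21]{Bar21} R.~Bartlett, \emph{Degenerating products of flag varieties and applications to the Breuil--M\'ezard conjecture}, arXiv preprint, August 2021.
\bibitem[Bar25]{Bar25} R.~Bartlett, \emph{Cycles relations in the affine grassmannian and applications to Breuil--M\'ezard for $G$-crystalline representations}, preprint.
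\bibitem[BLHL]{BLHL} R.~Bartlett, B.~V.~Le Hung, B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A.~Dotto, arXiv:2604.17466.
\bibitem[BG19]{BG19} R.~Bellovin, T.~Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory 13 (2019).
\bibitem[BS23]{BS23} B.~Bhatt, P.~Scholze, \emph{Prismatic $F$-crystals and crystalline Galois representations}, Camb. J. Math. 11 (2023).
\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg, H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal{N}=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
\bibitem[BM02]{BM02} C.~Breuil, A.~M\'ezard, \emph{Multiplicit\'es modulaires et repr\'esentations de $\GL_2(\ZZ_p)$ et de $\operatorname{Gal}(\overline{\QQ}_p/\QQ_p)$ en $\ell=p$}, Duke Math. J. 115 (2002).
\bibitem[Car]{Car} R.~Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.
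\bibitem[DL76]{DL76} P.~Deligne, G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
\bibitem[DuL]{DL23} H.~Du, T.~Liu, \emph{A prismatic approach to $(\varphi,\hat G)$-modules and $F$-crystals}, arXiv:2107.12240.
\bibitem[EdG]{EdG} D.~Edidin, W.~Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998); \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. 120 (1998); \emph{Riemann--Roch for equivariant Chow groups}, Duke Math. J. 102 (2000).
\bibitem[EG23]{EG23} M.~Emerton, T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215, 2023.
\bibitem[FLH]{FLH} T.~Feng, B.~V.~Le Hung, \emph{Mirror symmetry and the Breuil--M\'ezard conjecture}, arXiv:2310.07006.
\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
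\bibitem[Gao]{Gao} H.~Gao, \emph{Breuil--Kisin modules and integral $p$-adic Hodge theory}, arXiv:1905.08555.
\bibitem[GMW]{GMW} H.~Gao, Y.~Min, Y.~Wang, \emph{Hodge--Tate prismatic crystals and Sen theory}, arXiv:2311.07024.
\bibitem[GHS]{GHS} T.~Gee, F.~Herzig, D.~Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. 20 (2018).
\bibitem[GK14]{GK14} T.~Gee, M.~Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi 2 (2014).
\bibitem[HR]{HR} J.~Hall, D.~Rydh, \emph{Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory 13 (2019).
\bibitem[Her]{Her} S.~Herpel, \emph{On the smoothness of centralizers in reductive groups}, Trans. Amer. Math. Soc. 365 (2013).
\bibitem[HT15]{HT15} Y.~Hu, F.~Tan, \emph{The Breuil--M\'ezard conjecture for non-scalar split residual representations}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
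\bibitem[Jan81]{Jan81} J.~C.~Jantzen, \emph{Zur Reduktion modulo $p$ der Charaktere von Deligne und Lusztig}, J. Algebra 70 (1981).
\bibitem[Jan04]{Jan04} J.~C.~Jantzen, \emph{Nilpotent orbits in representation theory}, in Lie theory, Progr. Math. 228, 2004.
\bibitem[KL87]{KL87} D.~Kazhdan, G.~Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).
\bibitem[Kem]{Kem} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
\bibitem[Kis06]{Kis06} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, in Progr. Math. 253, 2006.
\bibitem[Kis08]{Kis08} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem[Kis09]{Kis09} M.~Kisin, \emph{The Fontaine--Mazur conjecture for $\GL_2$}, J. Amer. Math. Soc. 22 (2009).
\bibitem[KY]{KY} T.~Koshikawa, Z.~Yao, \emph{Logarithmic prismatic cohomology II}, arXiv:2306.00364.
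\bibitem[Kre]{Kre} A.~Kresch, \emph{Cycle groups for Artin stacks}, Invent. Math. 138 (1999).
\bibitem[LLHLM]{LLHLM} D.~Le, B.~V.~Le Hung, B.~Levin, S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).
\bibitem[Lev15]{Lev15} B.~Levin, \emph{$G$-valued crystalline representations with minuscule $p$-adic Hodge type}, Algebra Number Theory 9 (2015).
\bibitem[Lev16]{Lev16} B.~Levin, \emph{Local models for Weil-restricted groups}, Compos. Math. 152 (2016).
\bibitem[Lin]{Lin} Z.~Lin, \emph{The topological Breuil--M\'ezard conjecture for classical groups}, arXiv:2508.19722.
\bibitem[PR09]{PR09} G.~Pappas, M.~Rapoport, \emph{$\Phi$-modules and coefficient spaces}, Mosc. Math. J. 9 (2009).
\bibitem[PZ]{PZ} G.~Pappas, X.~Zhu, \emph{Local models of Shimura varieties and a conjecture of Kottwitz}, Invent. Math. 194 (2013).
\bibitem[Pa\v{s}15]{Pas15} V.~Pa\v{s}k\=unas, \emph{On the Breuil--M\'ezard conjecture}, Duke Math. J. 164 (2015).
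\bibitem[PY]{PY} D.~Pham, S.~Yin, \emph{On some new cases of the Breuil--M\'ezard conjecture for $\check G$-crystalline representations}, arXiv:2612.15926.
\bibitem[Tun21]{Tun21} S.-N.~Tung, \emph{On the automorphy of $2$-dimensional potentially semistable deformations of $G_{\QQ_p}$}, Algebra Number Theory 15 (2021).
\bibitem[Vas]{Vas} E.~Vasserot, \emph{Induced and simple modules of double affine Hecke algebras}, Duke Math. J. 126 (2005).
\end{thebibliography}
\end{document}
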